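\documentclass[oneside,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{\bf The First Non-universal Term in the Ground State Energy of a Dilute Two-dimensional Bose Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
At low density $\rho$, the ground state energy per particle of a two-dimensional Bose gas is determined, to high accuracy, by the scattering length $a$. We find the first term that is not. For every nonnegative, radial potential of finite range, the energy in the thermodynamic limit lies below that of hard discs with the same $a$ by $(16\pi\sigma+o(1))\rho^2|\ln(\rho a^2)|^{-3}$. Here $\sigma\geq0$ is an area given by the two-body problem, and $\hbar^2/2m=1$. We also treat partly attractive potentials. Strictly below the threshold for binding, their energy agrees with that of hard discs up to a relative error that is a power of $\rho$.
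\end{abstract}

\section{Introduction}

Consider bosons in the plane that interact through a radial potential $v$ of finite range and scattering length $a$. Let $e_v(\rho)$ be the ground state energy per particle in the thermodynamic limit at density $\rho$. We use units with $\hbar^2/2m=1$ and write $Y=|\ln(\rho a^2)|^{-1}$. Schick \cite{schick} found the leading behavior of $e_v$, and Lieb and Yngvason \cite{LY} proved, for $v\geq0$, that
\begin{equation}\label{schick}
e_v(\rho)=4\pi\rho Y\big(1+O(Y^{1/5})\big).
\end{equation}

The purpose of this paper is to determine how far the energy depends on $a$ alone, and what happens when $v$ is not everywhere nonnegative.

The sharpest published refinement of \eqref{schick} known to us is due to Fournais, Girardot, Junge, Morin and Olivieri \cite{FGJMO}. For $v\geq0$, hard discs included, they prove
\begin{equation}\label{lhy}
e_v(\rho)=4\pi\rho Y\Big(1-Y|\ln Y|+\big(2\Gamma+\tfrac12+\ln\pi\big)Y+O(Y^{1+c})\Big)
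\end{equation}
with some $c>0$, where $\Gamma$ is Euler's constant. A further term was calculated formally in \cite{MC}. None of these terms involves the shape of $v$.

Let $f$ be the zero energy scattering solution, normalized to equal $\ln(|x|/a)$ outside the range of $v$. Put
\begin{equation}\label{sigma}
\sigma(v)=\int_{\R^2}\big(f(x)^2-\ln_+^2(|x|/a)\big)\,dx .
\end{equation}
In terms of the effective range, defined by $\pi r_e^2=\int(\ln^2(|x|/a)-f^2)$, this is $\pi(a^2/2-r_e^2)$. Let $e_{\rm hd}$ be the energy of hard discs with scattering length $a$. Our main result, Theorem \ref{main}, is that for $v\geq0$
\begin{equation}\label{result}
e_v(\rho)=e_{\rm hd}(\rho)-16\pi\,\sigma(v)\,\rho^2Y^3+o(\rho^2Y^3).
\end{equation}
Relative to \eqref{schick} this term is exponentially small in $1/Y$, so no expansion in powers of $Y$ can reach it.

Effective range corrections have been calculated formally at the level of Bogoliubov's theory \cite{WC,sal,beane}, with results that do not all agree. The one-loop term of \cite{beane} is of order $\rho^2Y^4$. The term in \eqref{result} is larger because it collects contributions from three-particle configurations of all sizes between the range of $v$ and the healing length. Our starting point is a rigorous form of a relation of Werner and Castin \cite{WC}, which expresses the derivative of the energy with respect to the effective range through the amplitude for two particles to meet. The growth of the three-body wave function like the cube of a logarithm, which we also need, appears in the formal analysis of \cite{LYT}.

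The method of \cite{LY} requires $v\geq0$. In three dimensions, potentials with a small negative part were treated at leading order by Lee \cite{lee} and Yin \cite{yin}. We show in Theorem \ref{attr} that
\begin{equation}\label{result2}
e_v(\rho)=e_{\rm hd}(\rho)+O(\rho^{1+\eta})
\end{equation}
for some $\eta>0$, provided a slight increase of the attraction does not bind any number of particles. Hence \eqref{schick} and \eqref{lhy} hold for these potentials too. The sharper formula \eqref{result} is proved here only for $v\geq0$.

Section 2 gives bounds on the ground state that are uniform in the volume. Section 3 uses them to compare two potentials, and Section 4 evaluates the coefficient in \eqref{result}. Section 5, on attractive potentials, is independent of these arguments. Two few-body lemmas are proved in the appendices.

\section{Bounds on the Ground State Wave Function}

The Hamiltonian, understood as a quadratic form on symmetric functions, is
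\begin{equation}
H_N=-\sum_{i=1}^N\Delta_i+\sum_{i<j}v(x_i-x_j).
\end{equation}
We take $v$ radial, measurable and not almost everywhere zero. The unit of length is chosen so that $v$ vanishes outside $B_1$, where $B_r$ is the disc of radius $r$. Put $h=-2\Delta+v$. The function $f$ and the length $a$ are defined as in \cite[Theorem A.1]{LY}: $f$ minimizes $\int_{B_2}(2|\nabla f|^2+vf^2)$ for its boundary value, and $f=\ln(|x|/a)$ for $|x|\geq1$.

We use the following results of \cite{LY} for $v\geq0$. If $Y$ is formed with the density $N/L^2$ and is small, then the periodic and Neumann energies in a square of side $L$ satisfy
\begin{equation}\label{LYb}
E^{\rm per}(N,L)\leq\frac{4\pi N^2Y}{L^2}(1+CY),\qquad
E^{\rm Neu}(N,L)\geq\frac{4\pi N^2Y}{L^2}(1-CY^{1/5}),
\end{equation}
provided $N\geq CY^{-1/5}$. Moreover, $E^{\rm Neu}$ is superadditive in $N$.

Until the last part of Section 4, $v$ is \emph{bounded and nonnegative}. Then $f>0$, $rf'(r)$ increases from $0$ to $1$, and $\int vf=4\pi$. The constants in \eqref{LYb} and in Sections 2 and 3 depend on $v$ only through a positive lower bound on $a$. This will allow us to include hard cores later.

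We fix a small chemical potential $\mu>0$ and define
\begin{equation}
\xi=\mu^{-1/2},\quad \Lambda=\ln\xi,\quad \rho=\frac{\mu\Lambda}{4\pi},\quad
\epsilon=\frac{\rho^{3/2}}{\Lambda^{5/2}},\quad l(x)=\ln(2+|x|).
\end{equation}
For now $\rho$ is only an abbreviation. Note that $\epsilon^2$ is a constant times $\mu^3\Lambda^{-2}$, and that $\mu\rho\Lambda^2\ll\epsilon$. By \eqref{LYb} and superadditivity, for every $M$ and small $\mu$,
\begin{equation}\label{super}
E^{\rm Neu}(n,\ell)\geq M\mu(n-C_M\Lambda)\qquad(\xi\leq\ell\leq2\xi,\ n\geq0).
\end{equation}

We work on a torus of side $L\geq\xi^3$, with $v$ extended periodically. By \eqref{super} the minimum $\Omega=\min_N(E^{\rm per}(N,L)-\mu N)$ is attained. On Fock space put
\[
K=H-\mu N-\Omega\geq0 .
\]
Let $\Psi$ be a normalized, positive, translation invariant state of definite particle number with $K\Psi=0$. Let $b_z$ be the annihilation operator at $z$, and set
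\[
\psi_k(x_1,\dots,x_k)=b_{x_1}\cdots b_{x_k}\Psi,\qquad u_k=\|\psi_k\|.
\]
Thus $u_k^2$ is the $k$-particle density. The Schr\"odinger equation reads
\begin{equation}\label{hier}
(H_k+K-k\mu)\psi_k=-S_k,\qquad
S_k=\sum_{i=1}^k\int v(x_i-z)\,b_z^*\psi_{k+1}(x,z)\,dz ,
\end{equation}
where $H_k$ acts on $x=(x_1,\dots,x_k)$ and $K$ on the other particles. Inequalities between vectors, or between integral kernels, are meant pointwise. Since $S_k\geq0$,
\begin{equation}\label{FK}
\psi_k\leq e^{k\mu t}e^{-tH_k}e^{-tK}\psi_k,\qquad u_k\leq e^{k\mu t}e^{-tH_k}u_k .
\end{equation}
Inequalities of this type go back to \cite{HO}. By the Feynman--Kac formula they remain true if pair potentials, or their periodic images, are omitted from $H_k$. To use them we need the following lemma, proved in Appendix A.

\begin{lem}\label{heat}
Let $q_k(t,x)=(e^{-tH_k}1)(x)$ on $\R^{2k}$, and $R^2=\sum_{i<j\leq3}|x_i-x_j|^2$.

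{\rm A)} For all $t>0$,
\[
q_2\leq C\,\frac{l(x_1-x_2)}{l(t)},\qquad q_3\leq C\,\frac{l(x_1-x_2)\,l(R)^{3/2}}{l(t)^{5/2}} .
\]

{\rm B)} Fix $v$ and let $t\to\infty$. If all distances are at least $t^{1/2-o(1)}$, then $q_k\to1$. If all three distances are $t^{\tau/2+o(1)}$ with $0<\tau\leq1$, then $q_3\to\tau^3$.
\end{lem}

\begin{lem}\label{dens}
With constants depending on $k$, we have $u_k\leq C\rho^{k/2}$ and
\begin{equation}\label{uk}
u_k\leq C\rho^{k/2}\,l(x_1-x_2)/\Lambda,\qquad u_3\leq C\epsilon\, l(x_1-x_2)\,l(R)^{3/2}.
\end{equation}
There is also a function $g\geq0$ with $\int vg\leq C$ such that, for $|x_1-x_2|\leq1$,
\begin{equation}\label{ukg}
u_k\leq C\rho^{k/2}g(x_1-x_2)/\Lambda,\qquad u_3\leq C\epsilon\, g(x_1-x_2)\,l(x_1-x_3)^{3/2}.
\end{equation}
\end{lem}

\begin{proof}
Let $w(x)=e^{-|x|/\xi}$, with the distance on the torus. Put $n_w=\sum_jw(x_j)$ and $\chi_j=(1-w(x_j)/2)^{1/2}$. Multiply a state $\Phi$ by $\prod_{j\in I}\chi_j\prod_{j\notin I}(1-\chi_j^2)^{1/2}$, apply $K\geq0$ to the particles in $I$, and sum over all subsets $I$. The result is
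\[
\la K\ra_\Phi\geq\sum_j\big(\|\nabla_j\Phi\|^2-\|\nabla_j(\chi_j\Phi)\|^2\big)
+\sum_{i<j}\big\la v(x_i-x_j)(1-\chi_i^2\chi_j^2)\big\ra_\Phi-\frac\mu2\la n_w\ra_\Phi .
\]
Since $|\nabla w|\leq w/\xi$, the first sum is at least $\frac14\sum_j\int w(x_j)|\nabla_j\Phi|^2-C\mu\la n_w\ra_\Phi$. Also $1-\chi_i^2\chi_j^2\geq w(x_i)/2$. Divide the torus into squares $Q$ of side $\ell\in[\xi,2\xi]$, with particle numbers $n_Q$. As $w$ varies by a bounded factor on each square,
\[
K\geq c\sum_Q(\max_Qw)\,E^{\rm Neu}(n_Q,\ell)-C\mu n_w\geq\mu n_w-C\mu\Lambda .
\]
The last step is \eqref{super} with $M$ large. Now take $\Phi=n_w^m\Psi$, for which
\[
\la K\ra_\Phi=\int|\nabla n_w^m|^2\Psi^2\leq m^2\mu\la n_w^{2m-1}\ra_\Psi .
\]
This gives $\la n_w^{2m+1}\ra_\Psi\leq m^2\la n_w^{2m-1}\ra_\Psi+C\Lambda\la n_w^{2m}\ra_\Psi$, so $\la n_w^k\ra_\Psi\leq C\Lambda^k$ by H\"older's inequality. Hence the mean of $u_k^2$ over any product of squares of side $\xi$ is at most $C\rho^k$. By \eqref{FK}, $u_k\leq Ce^{\xi^2\Delta}u_k\leq C\rho^{k/2}$. A second use of \eqref{FK} with $t=\xi^2$, together with Lemma \ref{heat}, gives \eqref{uk}.

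For \eqref{ukg} let $g=\int_0^1e^{-th}l^{5/2}dt$. Then $hg\leq l^{5/2}$ and $g\leq C$ on $B_2$. Integration against a smooth cutoff gives $\int vg\leq C$. In the variables $\zeta=x_1-x_2$ and $\zeta'=x_3-(x_1+x_2)/2$ we have $l(R)\leq Cl(\zeta)l(\zeta')$, and $-\Delta+v(\zeta)$ acts as $h_\zeta-\frac32\Delta_{\zeta'}$. Insert \eqref{uk} in \eqref{FK}, keep only $v(\zeta)$, and average over $0<t<1$.
\end{proof}

To estimate $S_k$ we must move $b_z$ through $e^{-tK}$. Let $p_t$ be the kernel of $e^{t\Delta}$ and $V_z=\int v(z-z')b_{z'}^*b_{z'}dz'$. Let $U_t(z,z')$ be the operator valued kernel of $e^{-t(K-\Delta_z+V_z)}$. Then
\begin{equation}\label{comm}
b_ze^{-tK}=e^{\mu t}\int U_t(z,z')\,b_{z'}\,dz',\qquad 0\leq U_t(z,z')\leq p_t(z-z')e^{-tK}.
\end{equation}
Consider $\Phi,\Phi'\geq0$ and $t\leq2\xi^2$, and write $m(\Phi)=\sup_z\|b_z\Phi\|$. By \eqref{comm}, $m(e^{-tK}\Phi)\leq e^{\mu t}m(\Phi)$. Duhamel's formula to first order in $V_z$ therefore yields
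\begin{equation}\label{Ulow}
\la\Phi,U_t(z,z')\Phi'\ra\geq p_t(z-z')\big[\la\Phi,e^{-tK}\Phi'\ra-Ct\|v\|_1m(\Phi)m(\Phi')\big].
\end{equation}
From \eqref{comm} and the canonical commutation relation we also get
\begin{equation}\label{exch}
0\leq\la b_z^*\Phi,e^{-tK}b_{z'}^*\Phi'\ra-e^{\mu t}\la\Phi,U_t(z,z')\Phi'\ra\leq e^{2\mu t}m(\Phi)m(\Phi').
\end{equation}
In particular, for $t\leq\xi^2$,
\begin{equation}\label{create}
\|e^{-tK}b_z^*\Phi\|\leq e^{2\mu t}\big(Ct^{-1/2}\|\Phi\|+m(\Phi)\big).
\end{equation}
With $\Phi=\psi_{k+1}$ and \eqref{ukg} we conclude that, for $t\leq\xi^2$,
\begin{align}
\|e^{-tK}S_k\|&\leq C\rho^{k/2}\big(\Lambda^{-1}\sqrt{\rho/t}+\mu\big),\label{Sk}\\
\|e^{-tK}S_2\|&\leq C\big(t^{-1/2}\epsilon\, l(x_1-x_2)^{3/2}+\mu\rho\big).\label{S2}
\end{align}

\section{Bound for the Difference of Two Ground State Energies}

We regard $\psi_2(X+r/2,X-r/2)$ as a function $\psi(r)$ of $r\in\R^2$. Its values are Fock space valued functions of $X$, normed in $L^2(dX/L^2)$, so that $\|\psi(r)\|=u_2(r,0)$. Define $S(r)$ from $S_2$ in the same way. Then \eqref{hier} becomes
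\begin{equation}\label{pair}
(h+\B)\psi=-J,\qquad \B=K-\tfrac12\Delta_X\geq0,\qquad J=S-2\mu\psi .
\end{equation}
Let $\bar\psi$ be the angular mean of $\psi$, and put
\begin{equation}
A=e^{-\B}\bar\psi(2)/f(2),\qquad \phi=\psi-fA,\qquad \D=\la A,(\B-2\mu)A\ra .
\end{equation}
By \eqref{uk}, $\|A\|\leq C\mu$. The next lemma says that $\psi$ is close to $fA$ at short distances.

\begin{lem}\label{local}
We have $\|\B A\|\leq C\epsilon$, $\int_{B_2}\|\phi\|^2\leq C\epsilon^2$ and
\begin{equation}\label{cacc}
\int_{B_1}\Big(2f^2\|\nabla(\psi/f)\|^2+\la\phi,\B\phi\ra+\la\psi,S\ra\Big)\leq C\epsilon^2 .
\end{equation}
\end{lem}

\begin{proof}
The operators $K$ and $\Delta_X$ commute, so \eqref{S2} gives
\begin{equation}\label{J}
\|1(\B\leq2\lambda)J(r)\|\leq C\big(\lambda^{1/2}\epsilon\, l(r)^{3/2}+\mu\rho\big)\qquad(\lambda\geq\mu).
\end{equation}
Let $P_\mu=1(\B<2\mu)$, and $P_\lambda=1(\lambda\leq\B<2\lambda)$ for $\lambda=2\mu,4\mu,\dots$. Write
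\[
s=\max(1,\lambda^{-1/2}),\qquad j_\lambda=\lambda^{1/2}\epsilon\, l(s)^{3/2}+\mu\rho .
\]
For $\lambda>\mu$, \eqref{pair} implies $\|P_\lambda\psi\|\leq(-2\Delta+\lambda)^{-1}\|P_\lambda J\|$. For $\lambda=\mu$ we use $\|\psi\|\leq C\rho$. In both cases
\begin{equation}\label{shell}
\|P_\lambda\psi(r)\|\leq Cj_\lambda/\lambda\qquad(|r|\leq2s).
\end{equation}
Moreover,
\begin{equation}\label{sum}
\sum_{\lambda\leq1}j_\lambda l(s)+\sum_{\lambda>1}j_\lambda/\lambda\leq C\epsilon .
\end{equation}
Hence $\|\min(1,\B)\psi\|\leq C\epsilon$ on $B_2$. This bounds both $\B A$ and $(1-e^{-\B})\psi$ by $C\epsilon$.

The radial function $w=e^{-\B}\bar\psi$ satisfies $\|hw\|\leq C\epsilon$ on $B_2$, by \eqref{pair} and \eqref{S2}. Since $2(rf^2(w/f)')'=-rf\,hw$ and $f$ is nondecreasing, $\|(w/f)'\|\leq C\epsilon/f$. Integrating inward from $r=2$ gives $\|w-fA\|\leq C\epsilon$ on $B_2$.

By Bose symmetry $\psi$ is even, so $\psi-\bar\psi$ contains only angular momenta of modulus at least 2. For $\lambda\leq1$ let $y(r)^2$ be the angular mean of $\|P_\lambda(\psi-\bar\psi)\|^2$. Kato's inequality gives
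\[
(-2\Delta+8r^{-2})y\leq Cj_\lambda\qquad(0<r<2s),
\]
while $y(0)=0$ and $y(2s)\leq Cs^2j_\lambda$. By the maximum principle, $y\leq Cj_\lambda r^2(1+\ln(2s/r))$. Using \eqref{shell} for $\lambda>1$ and summing with \eqref{sum}, we obtain $\int_{B_2}\|\phi\|^2\leq C\epsilon^2$.

Finally, $(h+\B)\phi=-S+2\mu\psi-f\B A$. Take the scalar product with $\chi^2\phi$, where $\chi$ is smooth, supported in $B_2$ and equal to 1 on $B_1$. The left side of \eqref{cacc} is then at most
\[
\int\Big(2|\nabla\chi|^2\|\phi\|^2+\chi^2\la\phi,2\mu\psi-f\B A\ra+\chi^2f\la A,S\ra\Big).
\]
The first two terms are $O(\epsilon^2)$. By \eqref{comm} and \eqref{uk}, $\|b_zA(X)\|\leq C\epsilon$ when $|z-X|\leq2$. The definition of $S$ and \eqref{ukg} then give $\la A,S\ra\leq C\epsilon^2$ on $B_2$.
\end{proof}

We next estimate $\la A,\B A\ra$. Let $1\leq s\leq M\xi$ with $M$ fixed, and $P=1(\frac12\leq s^2\B\leq2)$. On the range of $P$ put $G(r)=K_0(|r|\sqrt{\B/2})$, where $K_0$ is the modified Bessel function. Then $(-2\Delta+\B)G=0$ for $r\neq0$. Let $\chi$ be a smooth radial cutoff that equals 1 for $2\leq|r|\leq\xi^2$ and vanishes for $|r|\leq1$ and for $|r|\geq2\xi^2$. By \eqref{pair},
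\[
\int\big[(-2\Delta+\B)(\chi G)\big]P\psi=-\int\chi GPJ .
\]
The region $|r|\geq\xi^2$ contributes $O(e^{-c\xi})$ to the left side. On $B_2$ we insert $\psi=fA+\phi$. The term with $\phi$ is $O(\epsilon\, l(s))$. By Green's formula the coefficient of $PA$ is
\[
4\pi r(f'G-fG')\big|_{r=2}+\B\int_{B_2}f\chi G=4\pi\ln s+O(1).
\]
Thus
\begin{equation}\label{green}
4\pi(\ln s)\,PA=-\int\chi\,GPJ\,dr+O\big(\|PA\|+\epsilon\, l(s)\big).
\end{equation}
For $s\leq\xi$ and $\lambda=s^{-2}$, each term on the right is $O(s^2j_\lambda)$, by \eqref{J} and \eqref{shell}. So $\|PA\|\leq Cs^2j_\lambda/l(s)$.

Choose a continuous $\theta$ supported in $[\frac12,2]$ with $\int\theta(s^2)^2ds/s=1$. Then
\begin{equation}\label{I}
\la A,\B A\ra=\int_0^\infty I(s)\,\frac{ds}s,\qquad I(s)=\|\B^{1/2}\theta(s^2\B)A\|^2 .
\end{equation}
The bounds on $\B A$, $PA$ and $A$ give, respectively,
\begin{equation}\label{Ib}
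I(s)\leq C\begin{cases}
\epsilon^2s^2&\text{for } s\leq1,\\
\epsilon^2l(s)+\mu^2\rho^2s^2/l(s)^2&\text{for } 1\leq s\leq\xi,\\
\mu^2/s^2&\text{for } s\geq\xi .
\end{cases}
\end{equation}
It follows that $|\D|\leq C\mu^3$.

Now let $v_0,v_1$ have the same scattering length, with scattering solutions $f_0,f_1$. For $0\leq\alpha\leq1$ set
\[
f_\alpha=(1-\alpha)f_0+\alpha f_1,\qquad
v_\alpha=\frac{(1-\alpha)v_0f_0+\alpha v_1f_1}{f_\alpha}.
\]
Then $v_\alpha$ is bounded and nonnegative, with scattering solution $f_\alpha$ and the same $a$. We drop the index and denote $d/d\alpha$ by a dot. The function $\gamma=\dot f/f$ is supported in $B_1$ and satisfies $|\gamma|\leq1/\min(\alpha,1-\alpha)$. Also
\[
\dot vf^2=2\nabla\cdot(f^2\nabla\gamma)=f_0f_1(v_1-v_0).
\]
The energy $\Omega$ is Lipschitz in $\alpha$. For almost every $\alpha$, the Feynman--Hellmann formula and the scalar product of \eqref{pair} with $\gamma\psi$ give
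\begin{align*}
L^{-2}\dot\Omega&=\frac12\int\dot v\,\|\psi\|^2=-\int f^2\nabla\gamma\cdot\nabla\|\psi/f\|^2\\
&=\int\gamma\Big(2f^2\|\nabla(\psi/f)\|^2+\la\psi,S\ra+\la\psi,(\B-2\mu)\psi\ra\Big)\\
&=\D\int f\dot f+O(\|\gamma\|_\infty\epsilon^2).
\end{align*}
The last step is Lemma \ref{local}. The integral of the error over $\mu^4\leq\alpha\leq1-\mu^4$ is $O(\Lambda\epsilon^2)=O(\mu^3/\Lambda)$.

For the two remaining intervals a crude bound suffices. We have $(h-2\mu)\|\psi\|\leq0$, while $F=f\cdot(2-r^2/4)$ satisfies $hF\geq2f>2\mu F$ on $B_2$. Hence $\|\psi\|\leq Cf$ there, and $L^{-2}|\dot\Omega|\leq C\int f_0f_1(v_0+v_1)\leq C$. We have proved the following.

\begin{thm}[Comparison of two potentials]\label{compare}
Let $v_0,v_1$ be bounded, nonnegative and supported in $B_1$, with the same scattering length. For small $\mu$ and all $L\geq\xi^3$,
\begin{equation}
\frac{\Omega(v_1)-\Omega(v_0)}{L^2}=\int_0^1\D(v_\alpha)\int f_\alpha(f_1-f_0)\,dx\,d\alpha+O(\mu^3/\Lambda),
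\end{equation}
and $|\D(v_\alpha)|\leq C\mu^3$. The constants, and the required smallness of $\mu$, depend only on a lower bound for $a$.
\end{thm}

\section{The First Non-universal Term}

It remains to evaluate $\D$. In this section $v$ is fixed, and limits refer to $\mu\to0$, uniformly in $L\geq\xi^3$. We form $q_k$ with the periodic potential. For times up to $\xi^2$, part B of Lemma \ref{heat} still holds, with distances measured on the torus. Put
\[
T=\xi^2\Lambda^{-1/2},\qquad \Theta_k=\rho^{-k/2}e^{T(\Delta-K)}\psi_k .
\]
Note that $\rho^{-1}\ll T\ll\mu^{-1}$. Since $\|\nabla\Theta_k\|\leq CT^{-1/2}$ and $\|K\Theta_k\|\leq C/T$, the vector $\Theta_k$ changes by $o(1)$ under displacements $o(\sqrt T)$, and under $e^{-tK}$ with $t=o(T)$.

\begin{lem}\label{factor}
{\rm A)} Uniformly in $x$, we have $u_k\leq(1+o(1))\rho^{k/2}$, $\|\Theta_k\|\to1$ and
\begin{equation}\label{fac}
\psi_k=\rho^{k/2}\big(q_k(T/\Lambda,x)\,\Theta_k+o(1)\big).
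\end{equation}

{\rm B)} If $|x_1-x_2|\leq2$, then, with $f=f(x_1-x_2)$,
\[
\psi_2=\rho\Lambda^{-1}(f\,\Theta_2+o(1)),\qquad u_4\leq\rho^2\Lambda^{-1}(f+o(1)).
\]
If in addition $|x_1-x_3|=\xi^{\tau+o(1)}$ with $0<\tau\leq1$, then
\begin{equation}\label{contact}
\psi_3=\rho^{3/2}\Lambda^{-1}\big(\tau^2f\,\Theta_3+o(1)\big).
\end{equation}
\end{lem}

\begin{proof}
A) Divide the torus into squares $Q$ of side $\ell\sim\xi\Lambda^{-1/3}$. Put $\bar n=\rho\ell^2$, which is of order $\Lambda^{1/3}$, and $y=n_Q/\bar n$. Using \eqref{LYb} for $y\leq8$ and superadditivity for $y>8$, we find
\[
E^{\rm Neu}(n_Q,\ell)-\mu n_Q\geq\tfrac12\mu\bar n\big(-1+\min\{(y-1)^2,1\}-o(1)\big).
\]
The upper bound in \eqref{LYb} gives $\Omega\leq-\frac12\mu\rho L^2(1-o(1))$. By translation invariance, $y\to1$ in probability. Its moments are bounded by Lemma \ref{dens}, so $y\to1$ in every $L^p$, $p<\infty$. Hence the mean of $u_k^2$ over any product of squares of side $\ell$ is $(1+o(1))\rho^k$. Since $\ell^2\ll T$, the inequality $u_k\leq e^{k\mu T}e^{T\Delta}u_k$ gives the bound on $u_k$.

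Duhamel's formula for \eqref{hier}, together with \eqref{Sk}, shows that
\begin{equation}\label{duh}
\|\psi_k-e^{-tH_k}e^{-tK}\psi_k\|\leq C\rho^{k/2}\int_0^t\sqrt{\mu/t'}\;q_k(t',x)\,dt'\qquad(t\leq T).
\end{equation}
The right side is $o(\rho^{k/2})$. Take $t=T$, put $T'=T/\Lambda$, and write $e^{-TH_k}=e^{-T'H_k}e^{-(T-T')H_k}$. Replacing the second factor by $e^{(T-T')\Delta}$ costs at most $C\rho^{k/2}e^{T'\Delta}(1-q_k(T,\cdot))$. This is $o(\rho^{k/2})$ by Lemma \ref{heat}. The resulting function is nearly constant on the scale $\sqrt{T'}$, and \eqref{fac} follows. Averaging the squared norm of \eqref{fac} over squares of side $\ell$ gives $\|\Theta_k\|\to1$.

B) For $k=3$ use \eqref{duh} with $t=\min(|x_1-x_3|^2,T)/\Lambda^2$. By Lemma \ref{heat} its right side is now $o(\rho^{3/2}/\Lambda)$. Write $e^{-tH_3}$ by the Feynman--Kac formula. Outside a set of paths of measure $O(\Lambda^{-4})$, no particle moves farther than $\sqrt{t\Lambda}$, and particles 1 and 2 end at least $\sqrt t\,\Lambda^{-2}$ apart.

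Along these paths only $v(x_1-x_2)$ acts. At their end points $f=\tau\Lambda(1+o(1))$. Since $e^{-th}f=f$, their total weight is
\[
\big(f(x_1-x_2)+o(1)\big)/(\tau\Lambda);
\]
the excluded paths contribute $O(1/\Lambda)$ to $e^{-th}f$, by Schwarz's inequality. At the same end points, \eqref{fac} and Lemma \ref{heat} give $e^{-tK}\psi_3=\rho^{3/2}(\tau^3\Theta_3(x)+o(1))$. This proves \eqref{contact}.

The same argument with $t=T/\Lambda^2$ gives the formula for $\psi_2$. It also gives $q_2(t,x)=(f+o(1))/\Lambda$, and then \eqref{FK} bounds $u_4$.
\end{proof}

In particular,
\begin{equation}\label{normA}
\|A\|=(1+o(1))\,\rho/\Lambda .
\end{equation}

\begin{lem}\label{spec}
{\rm A)} If $s/\xi$ is fixed, then $I(s)=o(\mu^3)$.

{\rm B)} If $s=\xi^\tau$ with $0<\tau<1$ fixed, then $I(s)=(12\pi\tau^2+o(1))\,\rho^3\Lambda^{-4}$.
\end{lem}

\begin{proof}
A) Let $|x_1-x_2|/\xi$ be fixed and positive, and put $t=\xi^2/\Lambda^2$. By \eqref{FK} and \eqref{comm}, $\la S_2,e^{T(\Delta-K)}\psi_2\ra$ is at least $e^{-2\mu T}$ times
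\[
\sum_{i=1}^2\int v(x_i-z)\,p_t(x-x')\,\la\psi_3(x,z),U_t(z,z')\psi_3(x',z')\ra\,dz\,dx'\,dz' .
\]
Apply \eqref{Ulow}. Its error term contributes $O(t\rho^4/\Lambda)=o(\mu\rho^2)$. In the main term use \eqref{contact} with $\tau=1$ for $\psi_3(x,z)$, and \eqref{fac} for $\psi_3(x',z')$. Since $\int vf=4\pi$, we get
\[
\la e^{-TK}S_2,e^{T\Delta}\psi_2\ra\geq(2-o(1))\,\mu\rho^2 .
\]
On the other hand, \eqref{create}, Lemma \ref{factor} and $\rho T\to\infty$ give
\[
\|e^{-TK}S_2\|\leq(2+o(1))\mu\rho,\qquad\|e^{T\Delta}\psi_2\|\leq(1+o(1))\rho .
\]
Therefore $e^{-TK}S_2=2\mu e^{T\Delta}\psi_2+o(\mu\rho)$. On the subspace $K\leq2/s^2$ we have $e^{-TK}=1+o(1)$, and $\rho\Theta_2=\psi_2+o(\rho)$ by \eqref{fac}. Hence $PJ(r)=o(\mu\rho)$ for fixed $r/\xi\neq0$. Dominated convergence in \eqref{green}, using \eqref{Sk}, gives $\|PA\|=o(\mu)$.

B) Put $\kappa=4\pi\tau^2\rho^{3/2}/\Lambda$ and $\hat S(y)=sS(sy)/\kappa$. Fix $y,y'\neq0$ and $t>0$. By \eqref{comm}--\eqref{exch}, for the vectors $\psi_3,\psi_3'$ occurring in $S$,
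\[
\la b_z^*\psi_3,e^{-ts^2K}b_{z'}^*\psi_3'\ra
=e^{\mu ts^2}p_{ts^2}(z-z')\la\psi_3,e^{-ts^2K}\psi_3'\ra+O(\rho^4/\Lambda^2).
\]
The error is negligible because $\rho s^2\to0$. Insert \eqref{contact} and convolve with the kernel of $e^{ts^2\Delta_X/2}$. We find that $\la\hat S(y),e^{-ts^2\B}\hat S(y')\ra$ tends to $\sum_{\pm,\pm}p_{3t/2}((\pm y\pm y')/2)$. In other words,
\begin{equation}\label{twopoint}
\la\hat S(y),\varphi(s^2\B)\hat S(y')\ra\to\int\varphi(\tfrac32k^2)\;4\cos\frac{k\cdot y}2\cos\frac{k\cdot y'}2\,\frac{d^2k}{(2\pi)^2}
\end{equation}
for $\varphi(\lambda)=e^{-t\lambda}$. By \eqref{Sk}, $e^{-s^2\B}\hat S(y)$ is uniformly bounded. Weierstrass's theorem thus extends \eqref{twopoint} to continuous $\varphi$ of compact support.

Now apply $\B^{1/2}\theta(s^2\B)$ to \eqref{green}. The error term there, and the part $2\mu\psi$ of $J$, contribute $o(\kappa)$. We take the squared norm and use \eqref{twopoint}, dominated convergence, and
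\[
\int K_0\big(\tfrac{\sqrt3}2|k||y|\big)\,2\cos\frac{k\cdot y}2\,d^2y=\frac{4\pi}{k^2}.
\]
The outcome is
\[
\frac{(4\pi\tau\Lambda)^2}{\kappa^2}\,I(s)\to\int\tfrac32k^2\,\theta(\tfrac32k^2)^2\Big(\frac{4\pi}{k^2}\Big)^2\frac{d^2k}{(2\pi)^2}=12\pi .\qedhere
\]
\end{proof}

Fix a small $\delta>0$. By \eqref{Ib}, the ranges $s\leq\xi^\delta$, $\xi^{1-\delta}\leq s\leq\delta\xi$ and $s\geq\xi/\delta$ contribute at most $(C\delta+o(1))\mu^3$ to \eqref{I}. On the other two ranges we use Lemma \ref{spec} and dominated convergence. Letting $\delta\to0$ gives $\la A,\B A\ra=(4\pi+o(1))\rho^3/\Lambda^3$. With \eqref{normA},
\begin{equation}
\D=\frac{4\pi\rho^3}{\Lambda^3}-\frac{2\mu\rho^2}{\Lambda^2}+o(\mu^3)=-\frac{\mu^3}{16\pi^2}+o(\mu^3).
\end{equation}
Let $p_v(\mu)=-\lim_{L\to\infty}\Omega/L^2$ be the pressure. Theorem \ref{compare} and dominated convergence in $\alpha$ now yield
\begin{equation}\label{press}
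p_{v_1}(\mu)-p_{v_0}(\mu)=\frac{\mu^3}{32\pi^2}\big(\sigma(v_1)-\sigma(v_0)+o(1)\big).
\end{equation}

We next remove the boundedness assumption. Let $v$ take values in $[0,\infty]$, and choose the unit of length so that its range is at most $1/2$. Let $v_n=\min(v,n)$. By the variational principle, $a_n\uparrow a$ and $f_n\to f$ in $L^2(B_1)$. Let $w_{m,n}(x)=\beta^2v_m(\beta x)$ with $\beta=a_m/a_n$. This potential has scattering length $a_n$ and, for large $m$, range at most 1.

Apply Theorem \ref{compare} to $v_n$ and $w_{m,n}$, and let $n\to\infty$ at fixed $m,\mu,L$. Only finitely many $N$ matter, by \eqref{super}. The energies for $v_n$ converge by monotone convergence of forms. The $w_{m,n}$ converge boundedly and in $L^2$ to a potential $w_m$ with scattering length $a$, so their energies converge too. Letting $L\to\infty$ afterwards gives
\[
|p_v(\mu)-p_{w_m}(\mu)|\leq C\mu^3\big(\|f-f_{w_m}\|_{L^2(B_1)}+1/\Lambda\big).
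\]
The norm tends to zero as $m\to\infty$. Hence \eqref{press} holds for unbounded potentials as well. We take $v_0$ to be the hard disc, for which $\sigma=0$.

From now on $\rho$ is again the density. We use the standard facts \cite{ruelle} that $\rho e_v(\rho)$ is convex, does not depend on the boundary conditions, and equals $\sup_\mu(\mu\rho-p_v(\mu))$. A maximizing $\mu$ is a subgradient of $\rho e_v(\rho)$. By convexity and \eqref{schick} it equals $8\pi\rho Y(1+o(1))$, both for $v$ and for hard discs. The difference $\rho e_{\rm hd}-\rho e_v$ lies between the values of $p_v-p_{\rm hd}$ at these two maximizers. So \eqref{press} gives our main result.

\begin{thm}[First non-universal term]\label{main}
Let $v:\R^2\to[0,\infty]$ be radial, measurable and of finite range, with scattering length $a>0$. Then, with $\sigma(v)$ as in \eqref{sigma},
\begin{equation}
\lim_{\rho\to0}\ \frac{|\ln(\rho a^2)|^3}{\rho^2}\,\big(e_{\rm hd}(\rho)-e_v(\rho)\big)=16\pi\,\sigma(v).
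\end{equation}
\end{thm}

{\it Remark:} By \cite[Lemma A.1]{LY}, $f\geq\ln_+(|x|/a)$. Hence $\sigma(v)>0$ unless $f$ is the hard disc solution, and then $e_v<e_{\rm hd}$ at all sufficiently low densities. In particular, no function of $\rho$ and $a$ alone can approximate $e_v$ for all $v\geq0$ with an error $o(\rho^2Y^3)$.

\section{Ground State Energy for Partly Attractive Potentials}

Let $v=v_+-v_-$ be as at the beginning of Section 2, with $v_-$ bounded and $v_+$ possibly infinite. We call $v$ \emph{subcritical} if, for some $g>1$, the Hamiltonian with potential $v_+-gv_-$ is nonnegative on $\R^{2N}$ for every $N$. Every $v\geq0$ is subcritical. With $c=(g-1)/(g+1)$ the condition implies
\begin{equation}\label{coerc}
H_N\geq c\Big(-\sum_i\Delta_i+\sum_{i<j}|v(x_i-x_j)|\Big).
\end{equation}
This holds without the symmetry restriction, which does not affect the bottom of the spectrum. By \eqref{coerc} with $N=2$, the scattering length is positive.

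In this section $E_v(n,\ell)$ is the Dirichlet energy. Since $0\leq E_v\leq E_{|v|}$, the usual argument of placing boxes side by side \cite{ruelle} applies at low density. It shows that $e_v$ exists, that $\rho e_v(\rho)$ is convex and at most $C\rho^2$, and that
\begin{equation}\label{tile}
E_v(n,\ell)\geq n\,e_v\big(n/(\ell+1)^2\big).
\end{equation}

Let $v$ and $\tilde v$ be subcritical, with the same scattering length. Constants may now depend on both. Resolvents are set equal to zero on the orthogonal complement of the form domain.

\begin{lem}\label{res}
There are $C$ and $0<\beta\leq1$ such that, on $L^2(\R^{2n})$, for all $n$ and $t\geq1$,
\[
\kappa:=\|(1+tH_n)^{-1}-(1+t\tilde H_n)^{-1}\|\leq Cn^4t^{-\beta}.
\]
\end{lem}

\noindent This is proved in Appendix B.

The lemma lets us transfer trial functions. Let $\Psi$ be a normalized Dirichlet ground state for $v$ in a square of side $\ell'$, with energy $E$. Put $\tilde\Psi=(1+t\tilde H_n)^{-1}\Psi$. Then $\la\Psi,\tilde\Psi\ra\geq1-tE-\kappa$, and
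\[
\la\tilde\Psi,\tilde H_n\tilde\Psi\ra+t^{-1}\|\tilde\Psi-\Psi\|^2=t^{-1}\la\Psi,\Psi-\tilde\Psi\ra\leq E+\kappa/t .
\]
Multiply $\tilde\Psi$ by $\cos\min(\pi/2,d/\sqrt t)$, where $d$ is the distance in $\R^{2n}$ to the configuration space of the square. Since $\tilde H_n\geq0$, the IMS localization formula shows that this raises the energy by at most $t^{-1}\|\tilde\Psi-\Psi\|^2$. It does not change the scalar product with $\Psi$. Thus, if $tE+\kappa<1$,
\begin{equation}\label{transfer}
E_{\tilde v}(n,\ell'+\pi\sqrt t)\leq\frac{E+\kappa/t}{(1-tE-\kappa)^2}.
\end{equation}

For small $\rho$ we choose
\[
\eta=\beta/28,\quad \delta=\rho^\eta,\quad \ell=\rho^{-1/2-\eta},\quad \ell'=(1+\delta)\ell,\quad t=\rho^{-1+\beta/4}.
\]
Let $\mu$ be a subgradient of $\rho e_{\tilde v}(\rho)$ at $\rho$, and $p=\mu\rho-\rho e_{\tilde v}(\rho)$. Then $0\leq\mu\leq C\rho$ and $0\leq p\leq C\rho^2$.

We divide the large system into cells and average over the position of the grid, a device familiar from \cite{CLY}. Take a partition of unity $\sum_{j\in\ell\mathbb Z^2}\chi(x-j)^2=1$ with $|\nabla\chi|\leq C/(\delta\ell)$. Here $\chi$ is supported in a square of side $\ell'$ and equals 1 on the concentric square of side $(1-\delta)\ell$. Apply it to every particle in the ground state for $v$.

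After averaging, the IMS error is at most $CN/(\delta\ell^2)$. Two particles within distance 1 are assigned to different cells with probability at most $C\delta$. By \eqref{coerc}, dropping the interaction between cells therefore costs at most $C\delta$ times the total energy. In the thermodynamic limit,
\begin{equation}\label{cells}
\rho e_v(\rho)-\mu\rho\geq\ell^{-2}\min_n\big(E_v(n,\ell')-\mu n\big)-C\rho^{2+\eta}.
\end{equation}

A minimizing $n$ has $E=E_v(n,\ell')\leq\mu n$. By \eqref{coerc}, \eqref{LYb} for $|v|$, and superadditivity, this forces $n\leq\rho^{-3\eta}$. Hence $E\leq C\rho^{1-3\eta}$ and $\kappa\leq C\rho^{9\eta}$, and the right side of \eqref{transfer} is at most $E+C\rho^{1+\eta}$. By \eqref{tile} and convexity, its left side is at least $\mu n-(\ell'+\pi\sqrt t+1)^2p$.

The right side of \eqref{cells} is thus at least $-p-C\rho^{2+\eta}$. This means $e_v\geq e_{\tilde v}-C\rho^{1+\eta}$. The two potentials may be interchanged, and $\tilde v$ may be the hard disc. We arrive at the following.

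\begin{thm}[Partly attractive potentials]\label{attr}
For every subcritical $v$ there are $C,\eta>0$ such that, for small $\rho$,
\begin{equation}
|e_v(\rho)-e_{\rm hd}(\rho)|\leq C\rho^{1+\eta}.
\end{equation}
In particular, \eqref{schick} and \eqref{lhy} hold for $v$.
\end{thm}

{\it Remarks:} 1. If some $H_N$ has negative spectrum, then widely separated clusters give $\limsup_{\rho\to0}e_v(\rho)<0$, and \eqref{schick} fails. For the family $v_+-gv_-$, the validity of \eqref{schick} is therefore decided for every $g\geq0$ except the critical value, which we leave open.

2. A hard core with a sufficiently shallow well is subcritical. Indeed, \cite[Corollary 3.1]{LY} bounds the hard core Hamiltonian below by a constant times the number of particles that have a neighbor within the range, and each particle has boundedly many such neighbors.

\appendix
\section{Appendix: Proof of Lemma \ref{heat}}

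We may assume $t$ is large. We have $e^{-th}f=f$, and $f\geq\frac14\ln t$ for $|x|\geq t^{1/4}$. A free path ends in $|x|<t^{1/4}$ with probability at most $Ct^{-1/2}$. Hence $e^{-th}1\leq4f/\ln t+Ct^{-1/2}$, which is the bound on $q_2$.

For three particles we construct comparison functions. Write $\la R\ra=(1+R^2)^{1/2}$. For $0<|\delta|\leq1/8$, $M\geq1$ and a positive radial $g$, put
\[
F=G^\delta\prod_{i<j}g(x_i-x_j)^{1+\delta},\qquad G=M+\ln\la R\ra .
\]
A direct computation in $\R^6$ gives $\Delta G\geq6/\la R\ra^2$. Let $\zeta_0=\nabla\ln G$. Let $\zeta_1,\zeta_2,\zeta_3$ be the gradients of the functions $\ln g(x_i-x_j)$, with $\zeta_1$ belonging to the closest pair. With $Z=|\zeta_0|+|\zeta_2|+|\zeta_3|$,
\begin{equation}\label{lapF}
\frac{\Delta F}F-(1+\delta)\sum_{i<j}\frac{2\Delta g}g(x_i-x_j)
=\delta\frac{\Delta G}G+\delta(1+\delta)|\zeta_1|^2+O(|\zeta_1|Z+Z^2).
\end{equation}
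If $Z\leq C/(\la R\ra G)$, then the right side divided by $\delta$ is at least
\[
\frac6{\la R\ra^2G}-\frac C{\delta^2\la R\ra^2G^2},
\]
which is positive for large $G$. In checking the condition on $Z$ we use that the two larger distances are comparable to $R$.

For $\delta<0$ choose
\[
g(r)=M+\int_0^r\big(2sf'(s)-1\big)_+\frac{ds}s .
\]
If $sf'(s)>\frac12$ with $s<1$, then $\ln(1/a)=f(1)>\frac12\ln(1/s)$. So the integrand vanishes for $s\leq a^2$. It follows that $0\leq g'\leq C/(1+r)$ and $0\leq g-M-\ln_+r\leq C$, and the condition on $Z$ holds everywhere. Moreover $2\Delta g\leq2vf\leq vg$ if $M\geq2f(1)$. For $M$ large, \eqref{lapF} gives $H_3F\geq0$, and hence
\begin{equation}\label{supersol}
e^{-tH_3}F\leq F .
\end{equation}

Take $\delta=-1/8$. Then $F\leq Cl(R)^{5/2}$, and $F\geq c\,l(t)^{5/2}$ if all distances exceed $t^{1/4}$. As for two particles, we obtain
\begin{equation}\label{q3}
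q_3(t,x)\leq C\big(l(R)/l(t)\big)^{5/2}.
\end{equation}
Let $s=2+R$. If $t\leq2s$, the bound on $q_3$ in part A follows from $q_3\leq q_2$. Otherwise write $q_3(t,\cdot)=e^{-sH_3}q_3(t-s,\cdot)$ and use \eqref{q3}. Paths with displacement at most $s$ contribute at most $Cq_2(s,x)(l(s)/l(t))^{5/2}$. The others contribute at most $Ce^{-cs}l(t)^{-5/2}$. This proves A.

The first statement in B is the familiar fact that planar Brownian motion started at distance at least $t^{1/2-o(1)}$ hits the unit disc before time $t$ with probability $o(1)$.

For the second statement we also need a subsolution. Take $\delta>0$, $g=f$ and $M=1$. By \eqref{lapF}, $H_3F\leq0$ for $R$ larger than some $R_1$. Let $C_1$ be the maximum of $F$ on $R\leq R_1$. Since $v\geq0$, the function $(F-C_1)_+$ is a subsolution everywhere, so
\begin{equation}\label{subsol}
F-C_1\leq e^{-tH_3}F .
\end{equation}
For either sign of $\delta$, $F=(1+o(1))(\tau\ln\sqrt t)^{3+4\delta}$ at the starting point. Except with probability $O(t^{-|\delta|})$, all distances at time $t$ lie between $t^{(1-|\delta|)/2}$ and $t^{(1+|\delta|)/2}$. There $F=(1+O(\delta))(\ln\sqrt t)^{3+4\delta}$. The exceptional paths are negligible, because $F$ grows only logarithmically. Thus \eqref{supersol} and \eqref{subsol} place all limit points of $q_3$ between $(1-C|\delta|)\tau^{3+4|\delta|}$ and $(1+C|\delta|)\tau^{3-4|\delta|}$. Let $\delta\to0$.\qed

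\section{Appendix: Proof of Lemma \ref{res}}

We may assume that $t$ is large and that all functions are real. Let $\Q$ be the form of $H_n$, and $\Q_t[Z]=\Q[Z]+\|Z\|^2/t$. For a pair $e=\{i,j\}$ write $x_e=x_i-x_j$. For two different pairs put $d_{ee'}=(|x_e|^2+|x_{e'}|^2)^{1/2}$. By \eqref{coerc} and Hardy's inequalities in four and in two dimensions,
\begin{equation}\label{hardy}
\int\frac{Z^2}{d_{ee'}^2}\leq C\Q[Z],\qquad \int\frac{Z^2}{(2+|x_e|)^2\,l(x_e)^2}\leq C\Q[Z].
\end{equation}
The second inequality uses $v\not\equiv0$. Let $\|G\|=t^{-1/2}$ and $\Phi=(H_n+1/t)^{-1}G$, so that $\Q_t[\Phi]\leq1$. Set $b=t^{1/4}$.

{\it Step 1: Removal of configurations with two close pairs.} Let $d=d_{ee'}$ and $g=\max(20b,\min(d,\sqrt t))^{-\alpha}$, with $\alpha>0$ small. The equation for $\Phi$ gives
\[
\Q_t[g\Phi]=\la g\Phi,gG\ra+\|\Phi\nabla g\|^2 .
\]
By \eqref{hardy} the last term is at most $C\alpha^2\Q[g\Phi]$. The preceding one is at most $Ct^{-\alpha/2}\Q_t[g\Phi]^{1/2}$, because $g\min(d,\sqrt t)\leq t^{(1-\alpha)/2}$. Thus $\Q_t[g\Phi]\leq Ct^{-\alpha}$, and
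\[
\int_{d\leq20b}\Big(|\nabla\Phi|^2+\sum_{i<j}|v(x_i-x_j)|\Phi^2+b^{-2}\Phi^2\Big)\leq Ct^{-\alpha/2}.
\]
Multiply $\Phi$ by a cutoff in the variable $b^{-1}\min d_{ee'}$. We obtain a function $\Phi_1$ that vanishes when some $d_{ee'}\leq10b$ and satisfies
\[
\Q_t[\Phi-\Phi_1]^{1/2}\leq\delta:=Cn^2t^{-\alpha/4}.
\]
We may assume $\delta\leq1$, since otherwise the lemma is trivial. If $Z$ is supported in $|x_e|\leq b$, then $\|Z\|\leq Cb\,l(b)\Q[Z]^{1/2}$ by \eqref{hardy}. The equation for $\Phi$ then gives
\begin{equation}\label{approx}
|\Q(\Phi_1,Z)|\leq C\delta\,\Q[Z]^{1/2}.
\end{equation}

{\it Step 2: One close pair.} Use coordinates $x=x_e$ and $y\in\R^{2n-2}$ in which $|\nabla Z|^2=2|\nabla_xZ|^2+|\nabla_yZ|^2$. If $\Phi_1(\cdot,y)$ does not vanish identically on $B_b$, then no other pair interacts for any $x\in B_b$. Define
\[
D(r)=\int_{2<|x|<r}\Big(f^2|\nabla_x(\Phi_1/f)|^2+|\nabla_y\Phi_1|^2\Big).
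\]
By \eqref{hardy}, $D(b)\leq C$. For $4\leq r\leq b/2$ let $A(y)$ be the mean of $\Phi_1/f$ over $r<|x|<2r$, and put $Z=\Phi_1-fA$. Let $\theta(x)$ equal 1 on $B_r$ and vanish outside $B_{2r}$, with $|\nabla\theta|\leq C/r$. The inequalities of Poincar\'e and Jensen on the annulus give
\[
\|Z\nabla\theta\|^2+\|\theta f\nabla_yA\|^2\leq C\big(D(2r)-D(r)\big).
\]
Since $hf=0$,
\[
\Q[\theta Z]=\Q(\Phi_1,\theta^2Z)-\int\theta^2f\,\nabla_yA\cdot\nabla_yZ+2\|Z\nabla_x\theta\|^2 .
\]
With \eqref{approx} and \eqref{coerc} this yields $\Q[\theta Z]\leq C(D(2r)-D(r)+\delta^2)$. On the other hand, \eqref{hardy} gives $D(r)\leq C\Q[\theta Z]+2\|\theta f\nabla_yA\|^2$. Hence
\[
D(r)\leq\vartheta D(2r)+\delta^2
\]
with a constant $\vartheta<1$. This is the hole filling argument of \cite{widman}. By iteration, $D(4)\leq C(b^{-c}+\delta^2)$.

{\it Step 3: Comparison.} Define $\tilde\Phi,\tilde\Phi_1,\tilde D$ in the same way from $\tilde v$ and some $\tilde G$ of norm $t^{-1/2}$. Let $\chi=\prod_e\chi_0(x_e)$, where $\chi_0$ is smooth, zero on $B_2$ and one outside $B_4$. On the supports of $\Phi_1$ and $\tilde\Phi_1$ at most one factor differs from 1. By \eqref{hardy}, both $\|(1-\chi)\Phi_1\|$ and $\tilde\Q_t[\chi\Phi_1]^{1/2}$ are at most $Cn$. Therefore
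\[
\la\tilde G,\Phi\ra=\tilde\Q_t(\tilde\Phi_1,\chi\Phi_1)+O(n\delta),\qquad
\la\tilde\Phi,G\ra=\Q_t(\chi\tilde\Phi_1,\Phi_1)+O(n\delta).
\]
Neither potential contributes to these forms, and $f=\tilde f$ outside $B_1$. The difference of the two forms is thus
\[
2\sum_e\int f\,\nabla\chi_0(x_e)\cdot\Big(\Phi_1\nabla_x(\tilde\Phi_1/f)-\tilde\Phi_1\nabla_x(\Phi_1/f)\Big).
\]
By Step 2 and \eqref{hardy} its modulus is at most $Cn^2(b^{-c/2}+\delta)$. Finally, the supremum of $|\la\tilde G,\Phi\ra-\la\tilde\Phi,G\ra|$ over $G$ and $\tilde G$ is $\kappa$.\qed

\end{document}
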